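# Rota's basis conjecture with a square-root error term

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any $n$ bases of a rank-$n$ matroid admit $n-O(\sqrt n\,\log^{3/2}n)$ disjoint transversal bases. The best previous bound, due to Montgomery and Sauermann, was $(1-o(1))n$. We also prove that $n$ disjoint rainbow independent sets can cover all but $O(n\log n)$ of the $n^2$ elements.

## 1. Introduction

Let $B_1,\dots,B_n$ be bases of a matroid $M$ of rank $n$. By taking parallel copies of repeated elements, we assume that they are disjoint. Give the elements of $B_c$ colour $c$, and call a set *rainbow* if its elements have distinct colours. A *transversal basis* is a rainbow basis. Rota's basis conjecture [12] asserts that there are $n$ disjoint transversal bases.

### Previous results

The conjecture is known in special cases. These include strongly base-orderable matroids [18], paving matroids [9], and vector spaces of characteristic zero whose dimension differs by one from an odd prime [7, 11, 12]. For general matroids, the successive lower bounds were as follows.

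| Authors | Disjoint transversal bases |
|---|---|
| Geelen and Webb [10] | $\Omega(\sqrt n)$ |
| Dong and Geelen [6] | $\Omega(n/\log n)$ |
| Bucić, Kwan, Pokrovskiy and Sudakov [4] | $(1/2-o(1))n$ |
| Montgomery and Sauermann [14] | $(1-o(1))n$ |

The last theorem is stated without a rate of convergence.

A related question is how many elements can be covered by $n$ disjoint rainbow independent sets. Pokrovskiy [16] covered all but $O(n^2/\sqrt{\log n})$. Arndt, Moseley, Pruhs, Swamy and Zlatin [1] partitioned all the elements into $n+O(n^{4/5}\log^{1/5}n)$ rainbow independent sets, so the largest $n$ of these miss $O(n^{9/5}\log^{1/5}n)$ elements. For vector spaces of characteristic zero, a theorem of Ercan [8, Theorem C] reduces the number missed to $O(n^{1.52})$. These results do not provide disjoint full bases.

### New results

**Theorem 1.** *There is an absolute constant $C$ such that, for every $n\ge2$, any $n$ bases of a rank-$n$ matroid have at least*
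$$n-C\sqrt n\,\log^{3/2}n$$
*disjoint transversal bases.*

To our knowledge, this is the first power-saving error term for the packing problem. The conjecture itself remains open. The first half of the proof is the following theorem, in which the colour classes need not be bases.

**Theorem 2.** *Let the ground set of a matroid of rank $n\ge1$ be a disjoint union of $m$ bases. Colour it with $n$ colours, each used exactly $m$ times. Then it can be partitioned into bases $A_1,\dots,A_m$ so that there are at most $18n\log_2(8n)$ pairs $(j,c)$ for which colour $c$ is missing from $A_j$.*

Take $m=n$, and keep one element of each colour present in each $A_j$. This shows that, in Rota's setting, **$n$ disjoint rainbow independent sets cover all but $18n\log_2(8n)$ elements.**

### Method

For Theorem 2 we remove one basis at a time by rounding a linear program. The colour errors in each basis are charged to the new tight sets that its removal creates. A chain of tight sets has length at most $n$, which bounds the total charge. The rounding uses iterative relaxation and uncrossing [2, 13], and it cuts long alternating paths in the spirit of [5].

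For Theorem 1 we repair the remaining errors one at a time. Each repair is a cascade of exchanges through many bases, an idea from [4]. Randomness is also used to complete partial bases in [14]. Our cascades are random, and they are designed to draw evenly on two small reservoirs of elements.

### Notation and tools

We write $r$ for rank, $\operatorname{cl}$ for closure, and $y(X)=\sum_{e\in X}y_e$. Unmarked logarithms are natural. We use three classical results; for the first two, see [17, Chapters 40–42].

* **Matroid union.** The unions of $k$ independent sets of $M$ are the independent sets of a matroid $M^{(k)}$. In it, $X$ has rank $\min_{Y\subseteq X}(k\,r(Y)+|X\setminus Y|)$.
* **Matroid intersection.** For two matroids on $U$, the largest common independent set has size $\min_X(r_1(X)+r_2(U\setminus X))$. The intersection of their base polytopes has only $0/1$ vertices. The base polytope of a matroid is given by $y\ge0$, $y(U)=r(U)$ and $y(X)\le r(X)$ for all $X$.
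* **Brualdi's theorem [3].** For bases $A$ and $B$, there is a bijection $\pi:B\to A$ such that $A-\pi(e)+e$ is a basis for every $e\in B$.

## 2. Proof of Theorem 2

Call a set $U$ a *$k$-pack* if it is a disjoint union of $k\ge1$ bases. Then $|X|\le k\,r(X)$ for all $X\subseteq U$. Call $X$ *tight in $U$* if equality holds. Let $\tau(U)$ be the largest length $\tau$ of a chain
$$\emptyset=X_0\subsetneq X_1\subsetneq\dots\subsetneq X_\tau=U$$
of tight sets. Ranks increase strictly along such a chain, so $1\le\tau(U)\le n$. Let $U_c$ be the set of elements of $U$ of colour $c$, and put
$$\delta(U)=\sum_{c=1}^n\big||U_c|-k\big|.$$

**Lemma 3.** *Every $k$-pack $U$ with $k\ge2$ contains a basis $A$ such that $U\setminus A$ is a $(k-1)$-pack and*
$$\delta(A)+\delta(U\setminus A)\le\delta(U)+36\log_2(8n)\,\big(\tau(U\setminus A)-\tau(U)\big).$$

Theorem 2 follows by applying the lemma repeatedly. Initially $\delta=0$, and the changes in $\tau$ telescope, so $\sum_j\delta(A_j)\le36n\log_2(8n)$. For a basis $A$, the number of missing colours is $\delta(A)/2$.

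**Proof of Lemma 3.** Consider the polytope
$$Q=\{y\in[0,1]^U:\ y(U)=n,\ \ y(X)\le r(X),\ \ |X|-y(X)\le(k-1)r(X)\ \ \forall X\subseteq U\}.$$
It is the intersection of the base polytopes of $M|U$ and of the dual of $(M|U)^{(k-1)}$. Its vertices are therefore the indicator vectors of the bases $A$ for which $U\setminus A$ is a $(k-1)$-pack.

Let $I_c$ be the closed interval with endpoints $1$ and $|U_c|-k+1$. The constant vector $y=1/k$ lies in $Q$ and has $y(U_c)\in I_c$ for every $c$. For every vertex $\mathbf 1_A$ of $Q$,
$$\delta(A)+\delta(U\setminus A)=\delta(U)+2\sum_c\operatorname{dist}(|A\cap U_c|,I_c).\tag{1}$$

For $y\in Q$, define
$$\mathcal L(y)=\{X:y(X)=r(X)\},\qquad \mathcal L'(y)=\{X:|X|-y(X)=(k-1)r(X)\}.$$
By submodularity, both families are closed under union and intersection. Both contain every set that is tight in $U$.

Call the successive differences of a chain its *layers*. Every member $X$ of either family is a union of layers of any maximal chain $(X_i)$ in that family. Otherwise some set $(X\cap X_i)\cup X_{i-1}$ could be added to the chain.

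Fix a chain $\mathcal X$ of tight sets of length $\tau(U)$.

**The rounding procedure.** We run rounds $t=0,\dots,t^*$, where $t^*=\lfloor\log_2(2n)\rfloor+1$. There are at most $\log_2(8n)$ rounds. Each round permanently *drops* the constraints of some colours. Initially no colour is dropped, and $Q_0=Q$.

In round $t$, choose a vertex $y_t$ of
$$\{y\in Q_t:\ y(U_c)\in I_c\text{ for every undropped colour }c\}.\tag{2}$$
Let $Q_{t+1}$ be the smallest face of $Q$ containing $y_t$. These faces are nested, and $y_t$ is feasible in the next round.

Let $F_t$ be the set of elements on which $y_t$ is fractional, so $F_{t+1}\subseteq F_t$. Choose a maximal chain $\mathcal X_t$ in $\mathcal L(y_t)$ extending $\mathcal X_{t-1}$, where $\mathcal X_{-1}=\mathcal X$. We use two kinds of subsets of $F_t$.

* A *block* is a nonempty intersection of $F_t$ with a layer of $\mathcal X_t$.
* A *group* is a nonempty set $F_t\cap U_c$, where $c$ is undropped and $y_t(U_c)$ is an integer.

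Blocks and groups have integer $y_t$-sums, so each has at least two elements. Form a multigraph $G_t$ on $F_t$, with a *block edge* for each block of size two and a *group edge* for each group of size two. Each vertex meets at most one edge of each type. Thus the components are alternating paths, possibly single vertices, and alternating cycles.

View each cycle as a path by omitting one of its group edges. In each of the resulting paths, with $v$ vertices say, *mark* both ends and the $\lceil v/2\rceil$-th vertex. Drop the colours of all marked elements. This completes the round. Note that a vertex is marked whenever it lacks a block edge or lacks a group edge.

**Claim 1.** *Every element of $F_{t^*}$ is marked.*

Let $v_t$ be the maximum of $2$ and the largest component size in $G_t$. Block edges are disjoint and have $y_t$-sum $1$, so there are at most $n$ of them. Hence $v_0-2\le2n$.

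Every group edge of $G_{t+1}$ is a group edge of $G_t$ with no marked end. A block edge of $G_{t+1}$ is either a block edge of $G_t$ or a subset of a larger block from round $t$. In the second case both its ends were marked, so it forms a whole component of $G_{t+1}$.

Consequently, each component of $G_{t+1}$ with more than two vertices is a subpath of one of the paths from round $t$. It avoids the group edge at the middle vertex of that path. Thus $v_{t+1}\le v_t/2+1$, and
$$v_{t^*}-2\le 2n/2^{t^*}<1.$$
All components of $G_{t^*}$ have at most two vertices, which proves the claim.

Let $\mathbf 1_A$ be any vertex of $Q_{t^*+1}$. By Claim 1, every colour that is never dropped satisfies $|A\cap U_c|=y_{t^*}(U_c)\in I_c$. Put
$$\ell=\tau(U\setminus A)-\tau(U).$$

**Claim 2.** *Every $G_t$ has at most $3\ell$ components.*

Extend $\mathcal X$ to a maximal chain $\mathcal Y$ in $\mathcal L'(y_t)$. Since $\mathbf 1_A\in Q_{t+1}$, every $Y\in\mathcal Y$ satisfies
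$$(k-1)r(Y)=|Y\setminus A|\le(k-1)r(Y\setminus A).$$
So $Y\setminus A$ is tight in $U\setminus A$ and has the same rank as $Y$.

Call a layer of $\mathcal Y$ *positive* if the rank increases across it. By the last observation, there are at most $\tau(U\setminus A)$ positive layers. On any other layer the sum of $1-y_t$ is zero, so that layer avoids $F_t$. Each of the $\tau(U)$ layers of $\mathcal X$ contains a positive layer of $\mathcal Y$. Discard one positive layer from each, leaving at most $\ell$ *extra* layers.

Suppose that a vector $\xi$ supported on $F_t$ has sum zero on every block, every group and every extra layer. The block equations give sum zero on every layer of $\mathcal X_t$, and hence on every layer of $\mathcal X$. It follows that $\xi$ has sum zero on every layer of $\mathcal Y$. Thus adding a multiple of $\xi$ preserves every constraint of (2) that holds with equality at $y_t$. Since $y_t$ is a vertex, $\xi=0$. These equations therefore have rank $|F_t|$.

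Suppose that $G_t$ has $a$ path components and $g$ cycle components. Count each block or group $S$ by giving weight $1/|S|$ to each of its elements. A vertex receives $1/2$ for each type of edge it has, and at most $1/3$ for each type it lacks. Exactly $2a$ vertex–type pairs lack an edge. So the total number of blocks and groups is at most
$$\frac{2|F_t|-2a}{2}+\frac{2a}{3}=|F_t|-\frac a3.$$
On each cycle, the sum of the block equations equals the sum of the group equations. These $g$ dependencies involve disjoint sets of equations. Therefore
$$|F_t|\le |F_t|-\frac a3-g+\ell,$$
and $a+g\le3\ell$, as claimed.

**The error.** If colour $c$ is first dropped in round $t$, then $y_t(U_c)\in I_c$, so
$$\operatorname{dist}(|A\cap U_c|,I_c)\le|F_t\cap U_c|.$$
Either $F_t\cap U_c$ is a group edge with a marked end, or all its elements are marked. At most $9\ell$ elements are marked in a round, so the colours dropped in that round contribute at most $18\ell$ in total. Summing over the rounds and using (1) proves the lemma. ∎

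## 3. Reservoirs and a first configuration

We now prove Theorem 1. By increasing $C$, we may assume that $n$ is large. Let $E=B_1\cup\dots\cup B_n$ be the ground set of $M$. For a large absolute constant $K$, put
$$s=\lceil K\sqrt n\log^{3/2}n\rceil,\qquad p=\frac sn,\qquad m=n-4s.$$
We will find $m$ disjoint transversal bases. Define also
$$L=2\lceil\log_2n\rceil+2,\qquad T=\Big\lceil\frac ns\log n\Big\rceil+1,\qquad D=\lceil40n\log n\rceil,$$
$$\Delta=7LD,\qquad \kappa=\frac{102}{sn},\qquad \varepsilon=\kappa\Delta,\qquad \beta=\kappa L.$$
There will be at most $D$ repairs. Each takes at most $T$ steps, and each step makes $O(L)$ exchanges.

Both $T\varepsilon$ and $LT^2/n$ are $O(n\log^3n/s^2)$, with absolute implied constants. We can therefore fix $K$ so that, for large $n$,
$$T\varepsilon=7DT\beta\le\frac1{100},\qquad \frac{LT^2}{n}\le\frac1{100},\qquad m\ge\frac n2.\tag{3}$$
In particular, $4LT\le s$ and $D/(mn)\le\varepsilon$.

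For $Y\subseteq[n]$, write $B_Y=\bigcup_{c\in Y}B_c$. A *test set* is a set $Z=B_Y\setminus\operatorname{cl}(X)$, where $Y\subseteq[n]$ and $X\subseteq E$. Since each $B_c$ is a basis,
$$|Z|\ge|Y|\,(n-r(X)).\tag{4}$$
Every flat is spanned by at most $n$ elements, so there are at most $2^n(n^2+1)^n\le n^{3n}$ test sets.

**Lemma 4.** *There are disjoint sets $R_1,R_2\subseteq E$ such that, for every test set $Z$ and $i=1,2$,*
$$|R_i\cap Z|\ge\tfrac12p|Z|-4n\log n,\qquad |(R_1\cup R_2)\cap Z|\le4p|Z|+4n\log n.$$

**Proof.** Independently put each element in $R_1$ with probability $p$, in $R_2$ with probability $p$, and otherwise in neither. Then
$$\mathbb E\exp(-|R_i\cap Z|)\le\exp(-p|Z|/2),\qquad \mathbb E\exp(|(R_1\cup R_2)\cap Z|)\le\exp(4p|Z|).$$
By Markov's inequality, each required inequality fails with probability at most $n^{-4n}$. Take a union bound. ∎

Fix these sets and put $R=R_1\cup R_2$.

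A *dummy* is a new element, parallel to an element of $E$, with an arbitrary colour in $[n]$. We identify each flat of the resulting parallel extension with the corresponding flat of $M$. A *configuration* is a sequence $(A_1,\dots,A_m)$ of disjoint rainbow bases, which may contain dummies. We call the $A_j$ its *columns*. An element of $E$ is *free* if it lies in no column. Every colour has at least $n-m=4s$ free elements.

**Lemma 5.** *There is a configuration with at most $D$ dummies in which every element of $R$ is free.*

**Proof.** On $E\setminus R$, consider $M^{(m)}$ and the partition matroid allowing $m$ elements of each colour. By the union and intersection formulas, they have a common independent set of size at least
$$\min_{X\subseteq E,\ Y\subseteq[n]}\Big(m\,r(X)+m(n-|Y|)+\big|(B_Y\setminus\operatorname{cl}(X))\setminus R\big|\Big).$$
For $Z=B_Y\setminus\operatorname{cl}(X)$, Lemma 4 and (4) give
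$$|Z\setminus R|\ge\frac mn|Z|-4n\log n\ge m(|Y|-r(X))-4n\log n.$$
So there is a common independent set of size at least $mn-4n\log n$.

Partition this set into $m$ independent sets, and extend each to a basis using dummies. Colour these dummies so that every colour occurs exactly $m$ times, and apply Theorem 2.

In each resulting basis, keep one element of each colour present. Replace its other elements by parallel dummies carrying the missing colours. This gives a configuration avoiding $R$, with at most $4n\log n+18n\log_2(8n)\le D$ dummies. ∎

It remains to eliminate the dummies.

## 4. Three exchange lemmas

Let $A$ be a rainbow basis, possibly containing dummies. Write $A(c)$ for its element of colour $c$. An element $e\in B_b$ is an *arc from $b$ to $c$* if $e\notin\operatorname{cl}(A-A(c))$. For $e\notin A$, this means that its fundamental circuit contains $A(c)$. One element may be an arc to several colours. A *walk* is a nonempty sequence of consecutive arcs, with repetitions allowed.

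**Lemma 6.** *If $e_1,\dots,e_l\in E\setminus A$ form a walk from $b$ to $b$, then there is a rainbow basis contained in $(A-A(b))\cup\{e_1,\dots,e_l\}$. It differs from $A$ in at most $l$ colours.*

**Proof.** Pass to a shortest walk from $b$ to $b$ using only these elements. Write its colours as $b=c_0,c_1,\dots,c_l=b$. Then $c_1,\dots,c_l$ are distinct, and $e_i$ is not an arc to $c_j$ for any $j>i$.

Replace $A(c_1),\dots,A(c_l)$ by $e_1,\dots,e_l$. The resulting set $A'$ has one element of each colour. The fundamental circuit of $e_i$ contains $A(c_i)$ but no $A(c_j)$ with $j>i$. By induction on $i$, the set $A'$ spans every $A(c_i)$. Hence it is a basis. ∎

Call $V\subseteq E$ *rich* if
$$|V\cap Z|\ge\tfrac14p|Z|-\Delta\quad\text{for every test set }Z.$$
A rich set supplies short walks that use its elements evenly.

**Lemma 7.** *Let $A$ be a rainbow basis and let $V\subseteq E\setminus A$ be rich. There is a randomised rule which, given $(b,c)\in[n]^2$, either fails or returns a walk from $b$ to $c$ with at most $L$ arcs, all in $V$. For a uniformly random pair $(b,c)$, the rule fails with probability at most $\varepsilon$, and it uses each given element with probability at most $\beta$.*

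**Proof.** We first prove the following statement.

> $(*)$ For every $W\subseteq V$, the proportion of pairs $(b,c)$ not joined by a walk of length at most $L$ in $V\setminus W$ is at most $\kappa(\Delta+|W|)$.

Put $q=17(\Delta+|W|)/s$. The claimed bound is $6q/n$, so assume that $q<n/6$.

Suppose that $Y,Y'\subseteq[n]$ and $|Y||Y'|\ge qn/4$. Every element of the test set
$$Z=B_Y\setminus\operatorname{cl}\{A(c):c\notin Y'\}$$
is an arc from $Y$ to $Y'$. By (4) and richness, $|V\cap Z|\ge sq/16-\Delta>|W|$. So $V\setminus W$ contains an arc from $Y$ to $Y'$.

Let $\Gamma(Y)$ be the set of colours receiving an arc of $V\setminus W$ from $Y$, and let $\Gamma[Y]=Y\cup\Gamma(Y)$. We have shown that $|\Gamma(Y)|>3n/4$ whenever $|Y|\ge q$.

Choose a maximal $X\subseteq[n]$ with $|X|\le2q$ and $|\Gamma[X]|\le2|X|$. Since $4q<3n/4$, we have $|X|<q$. For nonempty $Y\subseteq[n]\setminus X$ with $|Y|\le q$, maximality gives $|\Gamma[X\cup Y]|>2|X|+2|Y|$. Hence $|\Gamma[Y]\setminus X|>2|Y|$.

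Starting from any $b\notin X$ and repeating this expansion, we reach more than $q$ colours within $\lceil\log_2n\rceil$ steps. So more than $3n/4$ colours are reached from $b$ by walks of length at most $L/2$. The same argument with arcs reversed shows that all but at most $q$ colours $c$ are reached from more than $3n/4$ colours by such walks. Thus all but a proportion $2q/n$ of the pairs are joined, which proves $(*)$.

Each deterministic rule has a vector recording its failure probability and its probabilities of using the elements of $V$. Suppose that no convex combination of these vectors is coordinatewise at most $(\varepsilon,\beta,\dots,\beta)$. By the separating hyperplane theorem, there are a failure cost $\mu\ge0$ and element costs $\omega_e\ge0$ for which every rule has expected cost greater than $\mu\varepsilon+\beta\,\omega(V)$.

Let $\theta(b,c)$ be the minimum, over walks in $V$ of length at most $L$ from $b$ to $c$, of the largest element cost on the walk. Put $\theta=\infty$ if there is no such walk. Use a minimising walk when $L\theta\le\mu$, and fail otherwise. By $(*)$, this rule has expected cost at most
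$$L\int_0^{\mu/L}\mathbb P(\theta>t)\,dt\le L\kappa\int_0^{\mu/L}\big(\Delta+|\{e\in V:\omega_e>t\}|\big)\,dt\le\mu\varepsilon+\beta\,\omega(V).$$
This is a contradiction. ∎

The last lemma will allow a cascade to revisit columns that it has already changed. Its proof uses the sparse-certificate argument familiar from graph connectivity [15].

**Lemma 8.** *Let $A$ and $B$ be bases, let $f\ge0$ be an integer, and let $h:B\to[0,\infty)$. For each $x\in A$, let $H_x$ be a hyperplane that avoids $x$ and contains all but at most $f$ elements of $A-x$. Then*
$$\sum_{x\in A}\ \min_{y\in B\setminus H_x}h(y)\le(f+1)\sum_{y\in B}h(y).$$

**Proof.** Fix $t\ge0$ and put $G=\{y\in B:h(y)\le t\}$. By integration over $t$, it suffices to show that at most $(f+1)|B\setminus G|$ elements $x$ have $G\subseteq H_x$.

Successively choose disjoint sets $J_0,\dots,J_f\subseteq A$. Take each $J_i$ maximal among the remaining elements subject to $r(G\cup J_i)=r(G)+|J_i|$. Each has size at most $|B\setminus G|$.

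If $x$ lies in none of these sets, then $x\in\operatorname{cl}(G\cup J_i)$ for every $i$. At least one $J_i$ is contained in $H_x$. Since $x\notin H_x$, it follows that $G\not\subseteq H_x$. ∎

## 5. Removing a dummy

**Proposition 9.** *Consider a configuration with at least one and at most $D$ dummies. Let $V_1,V_2$ be disjoint sets of free elements, each of which remains rich after any deletion of at most $n$ elements. There is a random procedure producing sets $W_i\subseteq V_i$ with the following properties.*

1. *With probability at least $1/2$, it also produces a configuration with fewer dummies in which all elements of $V_1\setminus W_1$ and $V_2\setminus W_2$ are free.*
2. *For every $Z\subseteq E$ and $i=1,2$,*
$$\mathbb E\exp\Big(\frac{|W_i\cap Z|}{2L}\Big)\le\exp\Big(1+\frac{4T\beta\,|V_i\cap Z|}{2L}\Big).$$

**Proof.** Denote the initial columns by $A_j^0$ and the current columns by $A_j$. Choose one dummy and call it the *token*. Start with $W_1=W_2=\emptyset$. A colour is *touched* once some column has changed in that colour.

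Fix a rule from Lemma 7 for every pair $(A,V)$ to which that lemma applies. To *route* is to call the appropriate rule with fresh randomness. If a rule fails, the procedure aborts.

### The procedure

We perform at most $T$ steps. Suppose that, at the start of step $t$, the token is $a=A_j(b)$. Fix a Brualdi bijection $\pi:B_b\to A_j$. The step has three parts.

**(a) Obtain a free element $e$ of colour $b$.** If $t=1$, choose $e$ uniformly among the free elements of colour $b$.

If $t>1$, choose $k\in[m]$ and $d\in[n]$ uniformly and independently, and put $e=A_k(b)$. Abort if $e$ is a dummy, or if $k$ is the token's column at the start of step $t-1$ or step $t$. Otherwise route from $b$ to $d$ and from $d$ to $b$, with respect to $A_k$ and using $V_1\setminus W_1$. Apply Lemma 6 to the resulting closed walk to update $A_k$. Now $e$ is free.

**(b) Route to a random colour.** Let $b'$ be the colour of $\pi(e)$, so that $e$ is an arc from $b$ to $b'$ with respect to $A_j$. Choose $c\in[n]$ uniformly. Abort if $c=b$ or if $c$ is touched. Otherwise route from $b'$ to $c$, with respect to $A_j$ and using $V_2\setminus W_2$.

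**(c) Remove or move the token.** Choose $y\in B_c\setminus\operatorname{cl}(A_j-a)$ by the rule given below. Then $e$, the walk from (b), and $y$ form a walk from $b$ to $b$, with no element in $A_j$. Use Lemma 6 to update $A_j$, thereby removing $a$.

If $y$ was free, the procedure ends in *success*. Otherwise $y$ was in another column. Replace it there by a parallel dummy of colour $c$, which becomes the token.

At the end of the step, including a successful one, add to $W_i$ every element of $V_i$ that occurred as $e$, as $y$, or on a routed walk. If $T$ steps are completed without success, the procedure *times out*.

After each step the columns form a configuration, and the elements of $V_i\setminus W_i$ are free. These sets remain rich because $|W_i|\le4LT\le n$. The number of dummies never increases from one step to the next, and it decreases on success.

Since $c$ is untouched when it is chosen, $y$ is in its initial position just before (c). In particular, it is free at that point exactly when it was initially free.

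### Choosing $y$ and bounding the probability of timing out

We track changes to the columns with a vector $f\in\mathbb Z_{\ge0}^m$. Let $\mathbf 1_j$ denote the $j$-th unit vector. After step 1, put $f=2L\mathbf 1_j$. After each later step, replace $f$ by
$$f^{jk}=f+2L(\mathbf 1_j+\mathbf 1_k).$$
Apart from the placement of the current token, each column $A_i$ differs from $A_i^0$ in at most $f_i$ colours.

For $x\in E\cap A_j^0$, let $\mathcal H(f,x)$ be the set of hyperplanes that avoid $x$ and contain all but at most $f_j$ elements of $A_j^0-x$. It is nonempty because it contains $\operatorname{cl}(A_j^0-x)$. If the token $a$ has just replaced $x$, then
$$\operatorname{cl}(A_j-a)\in\mathcal H(f,x).\tag{5}$$

Define numbers $h_u(f,x)$ for $u\ge0$ and $x\in E$ as follows. If $x$ is initially free, put $h_u(f,x)=0$. If $x\in A_j^0$, put $h_0(f,x)=1$ and
$$h_u(f,x)=\max_{H\in\mathcal H(f,x)}\ \frac1{mn}\sum_{k=1}^m\sum_{c=1}^n\ \min_{y\in B_c\setminus H}h_{u-1}(f^{jk},y).\tag{6}$$
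In part (c) of step $t$, **we choose $y$ to minimise $h_{T-t}(f,y)$**, where $f$ is the vector after that step.

Given the history through a completed step $t$, the probability of timing out is at most $h_{T-t}(f,y)$. This is immediate if $y$ was free or $t=T$. In the other cases it follows by backward induction from (5) and (6). Indeed, the next step reaches (c) with any given pair $(k,c)$ with probability at most $1/(mn)$, and its part (a) does not change the token's column.

Put $S_u(f)=\sum_{x\in E}h_u(f,x)$. For each $x\in E\cap A_j^0$, let $H_x$ attain the maximum in (6). For a dummy $x\in A_j^0$, take $H_x=\operatorname{cl}(A_j^0-x)$. Applying Lemma 8 to $A_j^0$ and $B_c$ for every $j,k,c$ gives
$$S_u(f)\le\frac1{mn}\sum_{j=1}^m\sum_{k=1}^m(f_j+1)\,S_{u-1}(f^{jk}).$$
If $\|f\|_1\le s$, the coefficients on the right sum to at most $(m+s)/n=1-3p$. Induction on $u$ therefore gives
$$S_u(f)\le n^2(1-3p)^u\qquad\text{whenever }\|f\|_1+4Lu\le s.$$
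Apply this after step 1, using $4LT\le s$. We obtain
$$\mathbb P(\text{time out})\le n^2(1-3p)^{T-1}\le\frac1n.\tag{7}$$

### Aborts and use of the reservoirs

*Part (b).* Condition on the history at the start of step $t$. The routing rule used in (b) is then fixed.

For $t>1$, different choices of $k$ give different elements $e$, and hence different colours $b'$. So each pair $(b',c)$ is submitted to the rule with probability at most $1/(mn)\le2/n^2$. The rule fails with probability at most $2\varepsilon$, and it uses any given element with probability at most $2\beta$.

For $t=1$, each pair is submitted with probability at most $1/(4sn)$. The failure probability is then at most $\varepsilon n/(4s)\le T\varepsilon$.

A step touches at most $3L+3\le4L$ colours. So in every step, the probability of aborting because of the choice of $c$ is at most $4LT/n$.

*Part (a), for $t>1$.* Here we condition only on the history up to the end of part (a) of step $t-1$. Write $\widehat A_k$ for the columns at that moment.

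The set $V_1\setminus W_1$ to be used in step $t$ is already determined. Indeed, the intervening routing uses $V_2$, and choosing $y\in V_1$ would end the procedure. Only two columns change before step $t$ begins, and choosing either of them as $k$ causes an abort. This has probability at most $2/m$. For every other choice, $A_k=\widehat A_k$.

The colour $b$ in step $t$ is the colour $c$ in step $t-1$, which has not yet been drawn. So the probability of choosing an unchanged column whose element $e$ is a dummy is at most $D/(mn)\le\varepsilon$. Moreover, each triple $(k,b,d)$ is used for routing with probability at most $1/(mn^2)$. By Lemma 7, the two calls together fail with probability at most $2\varepsilon$, and they use any given element with probability at most $2\beta$.

Combining these bounds with (3), the total probability of an abort is at most
$$T\varepsilon+T\Big(\frac2m+5\varepsilon+\frac{4LT}{n}\Big)\le6T\varepsilon+\frac{5LT^2}{n}\le0.11.$$
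Together with (7), this proves property 1.

For property 2, fix $i$ and $Z$. For $2\le t\le T$, let $X_t$ be the number of elements of $V_i\cap Z$ on walks routed in step $t$. Put $X_t=0$ if that step is not reached. Then $0\le X_t\le2L$.

Use the conditioning described for part (a) when $i=1$, and that described for part (b) when $i=2$. In each case it determines all earlier $X_{t'}$, and the conditional mean of $X_t$ is at most $2\beta|V_i\cap Z|$. Since $\exp(z)\le1+2z$ on $[0,1]$, successive conditioning gives
$$\mathbb E\exp\Big(\frac1{2L}\sum_{t=2}^TX_t\Big)\le\exp\Big(\frac{4T\beta|V_i\cap Z|}{2L}\Big).$$
The only other possible elements of $W_i\cap Z$ are the first $e$, the elements of the first routed walk, and the final $y$. There are at most $L+2\le2L$ of these, so property 2 follows. ∎

## 6. Proof of Theorem 1

Start with the configuration from Lemma 5, and put $V_i=R_i$. We apply Proposition 9 repeatedly, each time replacing $V_i$ by $V_i\setminus W_i$. After $u$ applications, define
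$$\Psi_u=\sum_{i=1}^2\ \sum_{Z\text{ a test set}}\exp\Big(\frac{|(R_i\setminus V_i)\cap Z|-4uT\beta|R_i\cap Z|}{2L}\Big).$$
We maintain three conditions:

* there are at most $D-u$ dummies;
* all elements of $V_1$ and $V_2$ are free;
* $\Psi_u\le\exp(D+2u)$.

They hold initially, since $\Psi_0\le2n^{3n}\le\exp(D)$.

Suppose that they hold after $u$ applications and that a dummy remains. Then $u<D$, so every term of $\Psi_u$ is at most $\exp(3D)$. By (3),
$$|(R_i\setminus V_i)\cap Z|\le4DT\beta|R_i\cap Z|+6LD\le\tfrac12|R_i\cap Z|+6LD.$$
Lemma 4 now gives
$$|V_i\cap Z|\ge\tfrac14p|Z|-2n\log n-6LD\ge\tfrac14p|Z|-\Delta+n$$
for every test set $Z$. So Proposition 9 applies.

By property 2, $\mathbb E\Psi_{u+1}\le\exp(1)\Psi_u$. By property 1, some successful outcome therefore satisfies
$$\Psi_{u+1}\le2\exp(1)\Psi_u\le\exp(D+2(u+1)).$$
Choosing this outcome preserves all three conditions.

After at most $D$ applications, no dummy remains. The columns are then
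$$m=n-4\lceil K\sqrt n\log^{3/2}n\rceil$$
disjoint transversal bases of $M$. ∎
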